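\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\bd}{\partial}

\begin{document}

\title{Artin groups of large type are virtually poly-free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Artin group of large type is virtually poly-free.
More precisely, its pure subgroup has a free normal subgroup whose quotient
embeds in a finite direct product of free-by-free groups. The same is proved
for the triangle Artin groups of type $(2,3,m)$ with $m\ge 10$, which answers
a question of Wu and Ye for all but two values of $m$. The free-by-free groups
are given by explicit actions, and a coloring of the walls of the Coxeter
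group shows that finitely many of them suffice.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Call a group \emph{poly-free} if it has a finite subnormal series whose
factors are free groups, of any rank, and \emph{free-by-free} if it is a
semidirect product of two free groups. Let $S$ be a finite set, and choose a
label $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for each pair of distinct
elements. The \emph{Artin group} $A$ is generated by $S$, with a relation
$sts\cdots=tst\cdots$ between words of length $m_{st}$ for each finite label.
Imposing $s^2=1$ for all $s$ gives the \emph{Coxeter group} $W$, and the kernel
$P$ of $A\to W$ is the \emph{pure} Artin group. The group $A$ is
\emph{right-angled} if all finite labels equal $2$, \emph{even} if all finite
labels are even, and of \emph{large type} if all labels are at least $3$. When
$|S|=3$ and the labels are finite, $A$ is a \emph{triangle} Artin group.

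Bestvina \cite{Be} asked whether Artin groups are virtually poly-free.
Pure braid groups are poly-free, as are several other pure Artin groups with
finite $W$ \cite{Br}. Right-angled Artin groups are poly-free
\cite{DK,Ho,HS}, and so are even Artin groups of FC type \cite{BMP,Wu} and
even Artin groups of large type \cite{BG}. Odd labels have been treated mainly
through splittings as graphs of free groups. Using the splittings of
Jankiewicz \cite{Ja}, Jankiewicz and Schreve \cite{JS} and Wu and Ye \cite{WY}
obtained virtual poly-freeness for the large-type groups whose defining graph
admits a suitable orientation. Wu and Ye proved it for all triangle Artin
groups other than those of type $(2,3,m)$ with $m\ge7$ odd, which they left
as an open problem.

This paper settles the question for large type.

\begin{thmA}
Let $A$ be an Artin group of large type. Then $P$ has a free normal subgroup
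$K$ such that $P/K$ embeds in a direct product of finitely many free-by-free
groups. In particular, $P$ is poly-free and $A$ is virtually poly-free.
\end{thmA}

To our knowledge this is new already for four generators with all six labels
equal to $3$. Passing to a subgroup of finite index is necessary, since the
triangle Artin group of type $(3,4,5)$ has a perfect commutator subgroup
\cite{WY}. By the extension theorem of \cite{DS}, Theorem~A also implies that
Artin groups of large type have finite asymptotic dimension.

The method allows some labels to equal $2$.

\begin{thmB}
The conclusions of Theorem~A hold for the triangle Artin group of type
$(2,3,m)$ whenever $m\ge10$.
\end{thmB}

Thus $(2,3,7)$ and $(2,3,9)$ are the only triangle types left undecided. We do
not settle these two cases, nor Bestvina's question in general.

Our starting point is the construction of Hermiller and \v Suni\'c \cite{HS}
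for right-angled groups. They color the generators, declare one color to be
dead, and write down an action of the living generators on a free group built
from the dead ones. The number of colors then bounds the length of the series.
A generator incident to an odd label cannot be killed on its own, so we work in
$P$ and color the \emph{walls} of $W$ instead. Two dead walls are allowed to
cross, provided that a living wall passes through the crossing. This is the
condition familiar from fiber-type arrangements \cite{FR}, and it is enough to
define an action on the free group generated by the dead walls. No single
homomorphism obtained in this way needs to have a free kernel. We show that
finitely many of them have kernels whose intersection is free.

Several other ideas are borrowed. Proposition~\ref{prop:action} is related to
the poly-freeness of algebraically clean graphs of free groups \cite{JS,WY}.
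Proposition~\ref{prop:free} is a cellular form of an argument of Wu
\cite[Lemma~2.6]{Wu}. Coloring walls by means of finite quotients of $W$ is a
standard device; see \cite{DJ}.

\subsection*{Organization}
Section~\ref{sec:background} collects facts about poly-free groups, Coxeter
groups and pure Artin groups. In Section~\ref{sec:action} we construct the
homomorphisms to free-by-free groups, and in Section~\ref{sec:color} we carry
out the coloring. Section~\ref{sec:kernel} combines the two into a criterion
for poly-freeness. The criterion is verified for large type in
Section~\ref{sec:large}, proving Theorem~A, and for type $(2,3,m)$ in
Section~\ref{sec:triangle}, proving Theorem~B. A worked example closes the paper.

\section{Background}\label{sec:background}

\subsection{Poly-free groups}

Subgroups and extensions of poly-free groups are poly-free, as one sees by
intersecting and concatenating series. The same therefore holds for finite
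direct products.

\begin{propn}\label{prop:virtual}
If $P$ is poly-free, then $A$ is virtually poly-free.
\end{propn}

\begin{proof}
By Haglund and Wise \cite{HW1,HW2}, some finite-index subgroup $W'$ of $W$
embeds in a finitely generated right-angled Artin group. Hence $W'$ is
poly-free by \cite[Theorem~A]{HS}. The preimage of $W'$ in $A$ has finite index
and is an extension of $W'$ by $P$.
\end{proof}

\subsection{Coxeter groups}

From now on $W$ is assumed to be \emph{two-dimensional}: no three elements of
$S$ generate a finite group. This holds in the situations of both theorems.
The facts in this subsection are standard; see \cite{BB,Da}.

The Davis complex $\Sigma$ has vertex set $W$, edges $\{w,ws\}$ for $s\in S$,
and a $2m_{st}$-gon of \emph{type} $\{s,t\}$ for each coset of a finite
subgroup $\langle s,t\rangle$. These $2$-cells are called \emph{polygons}.

Let $V$ be the real vector space with basis $\{\alpha_s\}_{s\in S}$. Put
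$\kappa_{st}=2\cos(\pi/m_{st})$, read as $2$ when $m_{st}=\infty$, and define a
symmetric bilinear form by $(\alpha_s,\alpha_s)=2$ and
$(\alpha_s,\alpha_t)=-\kappa_{st}$. The group $W$ acts by
$sv=v-(v,\alpha_s)\alpha_s$ and preserves the form. The vectors $w\alpha_s$ are
the \emph{roots}. Each root is positive or negative, according to the common
sign of its coordinates.

Each reflection $wsw^{-1}$ has a \emph{wall}, whose roots are $\pm w\alpha_s$.
The edge $\{w,ws\}$ is \emph{dual} to this wall. A wall \emph{crosses} a polygon
if it is dual to one of its edges, and two distinct walls \emph{cross} if they
cross a common polygon.

\begin{enumerate}
\item[(W1)] A $2m$-gon is crossed by $m$ walls, each dual to two opposite
edges. The edges dual to a wall $H$ and the polygons crossed by $H$ are
respectively the vertices and the edges of a tree, which we identify with $H$.
The wall separates $\Sigma$ into a \emph{lower} side, containing $1$, and an
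\emph{upper} side.
\item[(W2)] Walls with roots $\alpha,\beta$ cross if and only if
$|(\alpha,\beta)|<2$, and they then cross exactly one common polygon. The roots
of the walls crossing a $2m$-gon are $2m$ equally spaced vectors in a Euclidean
plane. In particular, the form takes only finitely many values in $(-2,2)$ on
pairs of roots.
\item[(W3)] A generator $s$ is a \emph{descent} of $w$ if $ws$ is shorter than
$w$, or equivalently if $w\alpha_s$ is negative. The descents of $w$ generate a
finite group, so there are at most two.
\item[(W4)] If $\beta,\gamma$ are positive roots and $w\beta,w\gamma$ are
negative, then $(\beta,\gamma)>-2$.
\end{enumerate}
To see (W4), note that otherwise infinitely many roots would be nonnegative
combinations of $\beta$ and $\gamma$, whereas $w$ makes only finitely many
positive roots negative.

\subsection{Pure Artin groups}

Let $X$ be the cover of the presentation complex of $A$ with fundamental group
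$P$. Its vertex set is $W$. Over each edge $\{w,ws\}$ of $\Sigma$ it has two
oriented edges, $w\to ws$ and $ws\to w$, which we call \emph{arrows}. The loop
they form is the \emph{meridian} of the edge. For each polygon and each of its
vertices $w$, there is one $2$-cell of $X$. It equates the two paths that begin
at $w$ and follow arrows halfway around the polygon.

If a tree $T$ maps to $\Sigma$, taking edges to edges, let $X(T)$ be the graph
obtained by replacing each edge of $T$ with two arrows. It maps to $X$.
Choosing one arrow over each edge gives a maximal tree in $X(T)$, and the
meridians, joined to a base point in that tree, form a basis of $\pi_1X(T)$.

\section{Homomorphisms to free-by-free groups}\label{sec:action}

Let $H$ be a wall and let $B$ be a subtree of $H$. Removing the two edges dual
to $H$ from the boundary of a polygon of $B$ leaves a lower path and an upper
path. Gluing the lower paths according to $B$ gives a tree $\bd^-B$ mapping to
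$\Sigma$, and the upper paths give a tree $\bd^+B$. By (W2), each wall other than
$H$ that crosses a polygon of $B$ is dual to exactly one edge of $\bd^-B$ and
one edge of $\bd^+B$. We call these the \emph{transverse walls} of $B$.

\begin{lem}\label{lem:strip}
The $2$-cells of $X$ over the polygons of $B$, together with the arrows over
the edges of $B$ dual to $H$, form two strips $\Theta\times[0,1]$. Here $\Theta$
is a connected graph whose vertices are those dual edges. Each strip is
attached by homotopy equivalences $f_0,f_1$ from $\Theta$ to $X(\bd^-B)$ and
$X(\bd^+B)$, in some order. Moreover, $\pi_1\Theta$ has a basis indexed by the
transverse walls, and both $f_0$ and $f_1$ send the element indexed by $L$ to a
conjugate of the meridian dual to $L$, or of its inverse.
\end{lem}

\begin{proof}
First let $B$ be a single $2m$-gon, with edges $e,e'$ dual to $H$. Orient the
lower and upper paths from $e$ to $e'$. If the lower path meets the walls
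$L_1,\dots,L_{m-1}$ in this order, the upper path meets them in the reverse
order. For $0\le i\le m-1$, let $\gamma_i^\pm$ be the path in $X(\bd^\pm B)$
from $e$ to $e'$ that runs against an arrow over the edges dual to
$L_1,\dots,L_i$, and along an arrow over the remaining edges. Write
$e^\uparrow,e'^\uparrow$ for the arrows from the lower side to the upper side.
The $m$ relations beginning at lower vertices can be rewritten as
\[
\gamma_i^-\,e'^\uparrow=e^\uparrow\,\gamma_i^+\qquad(0\le i\le m-1).
\]
So they form a strip over the graph $\Theta$ with two vertices and $m$ edges
$\theta_i$, attached by $f_0(\theta_i)=\gamma_i^-$ and
$f_1(\theta_i)=\gamma_i^+$.

The paths $\gamma_{i-1}^\pm$ and $\gamma_i^\pm$ differ only over the edge dual
to $L_i$. Thus $\theta_{i-1}\theta_i^{-1}$ is sent to a conjugate of the
meridian of that edge. On each side, the conjugating paths lie in a single
maximal tree. Hence the basis $\{\theta_{i-1}\theta_i^{-1}\}$ is sent to a
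basis, and $f_0,f_1$ are homotopy equivalences relative to the two end vertices.
Exchanging the two sides gives the second strip.

For general $B$, glue these graphs along their vertices according to the tree $B$.
\end{proof}

A pair $(\cL,\cD)$ of disjoint sets of walls is \emph{admissible} if
\begin{enumerate}
\item[(A1)] no two walls of $\cL$ cross, and
\item[(A2)] every polygon crossed by two walls of $\cD$ is crossed by a wall of
$\cL$.
\end{enumerate}
We call the walls of $\cL$ \emph{living} and those of $\cD$ \emph{dead}. A wall
need not be of either kind. The pair \emph{detects} a subtree $B$ of a wall $H$
if $H$ is living and all transverse walls of $B$ are dead.

\begin{propn}\label{prop:action}
For each admissible pair $(\cL,\cD)$ there are a free-by-free group $G$ and a
homomorphism $\psi\colon P\to G$ with the following property. If the pair
detects $B$, then the composition $\pi_1X(\bd^-B)\to P\to G$ is injective.
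\end{propn}

\begin{proof}
We label the arrows of $X$ by elements of a group $G$ so that all the relations
of $X$ hold. Let $F(\cD)$ be the free group on the set $\cD$. First consider the
arrows that do not cross living walls. An arrow passing from the lower to the
upper side of a dead wall $L$ is labeled $L$. All the others are labeled $1$.
Write $\lambda(\gamma)\in F(\cD)$ for the label of a path made of such arrows.

Suppose that a polygon is crossed by no living wall. By (A2) it is crossed by
at most one dead wall. The two sides of any relation over this polygon cross
that wall once, in the same direction, so they have equal labels.

Now let $H$ be a living wall, and let $\cD_H$ be the set of dead walls crossing
$H$. By (A1), $\lambda$ is defined on $X(\bd^\pm H)$. Use the maximal tree of
$X(\bd^\pm H)$ formed by the arrows pointing to the lower sides of their walls.
This tree has trivial labels. The meridians dual to dead walls are sent
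bijectively to the elements of $\cD_H$, and the other meridians are sent to $1$.

Fix one of the two strips $\Theta\times[0,1]$ of $H$ and a vertex $e_0$ of
$\Theta$, and put $\lambda_i=\lambda\circ f_i$. By Lemma~\ref{lem:strip}, both
$\lambda_0$ and $\lambda_1$ map $\pi_1(\Theta,e_0)$ onto $F(\cD_H)$. They have
the same kernel, namely the normal closure of the basis elements indexed by
walls that are not dead. So there is an automorphism $\varphi$ of $F(\cD_H)$
with
\[
\lambda_1=\varphi\circ\lambda_0\quad\text{on }\pi_1(\Theta,e_0).
\]
Extend $\varphi$ to $F(\cD)$ by fixing the dead walls outside $\cD_H$.

Introduce a letter $\tau$ for each strip of each living wall, and let it act by
the corresponding automorphism: $\tau^{-1}g\tau=\varphi(g)$ for $g\in F(\cD)$.
This defines a semidirect product
\[
G=F(\cD)\rtimes F(\{\tau\}).
\]
For a vertex $e$ of $\Theta$, choose a path $\sigma$ in $\Theta$ from $e_0$ to
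$e$, and label the arrow $\{e\}\times[0,1]$ by
\[
\lambda_0(\sigma)^{-1}\,\tau\,\lambda_1(\sigma).
\]
By the definition of $\varphi$, this does not depend on $\sigma$. If $\theta$ is
an edge of $\Theta$ from $e$ to $e'$, then using $\sigma\theta$ for $e'$ shows
that the relation given by $\theta\times[0,1]$ holds. All the relations of $X$
are now satisfied, so the labels define $\psi$.

If the pair detects $B$, then $\lambda$ sends a basis of $\pi_1X(\bd^-B)$ to
distinct elements of the basis $\cD$. This proves injectivity.
\end{proof}

\section{Coloring the walls}\label{sec:color}

A \emph{pattern} is an admissible pair $(\cL,\cD)$ such that every dead wall
crosses some living wall, and the form takes only finitely many values on pairs
of roots of walls in $\cL\cup\cD$. We will enlarge a pattern to a pair that is a
union of color classes. The first lemma provides part of the coloring.

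\begin{lem}\label{lem:divide}
There is a finite-index normal subgroup $W_0$ of $W$ with the following
property. Suppose that the walls of reflections $r,r'$ cross in a $2m$-gon, and
that the walls of $r_1,r_1'$ cross in a $2m_1$-gon. If $r_1\in rW_0$ and
$r_1'\in r'W_0$, then $m$ divides $m_1$.
\end{lem}

\begin{proof}
For each finite label $m_{st}$ and each divisor $j\ge2$ of it, let $W(s,t,j)$ be
the Coxeter group obtained by replacing that label with $j$. These groups are
quotients of $W$, and they include $W$ itself. By Selberg's lemma, each has a
torsion-free normal subgroup of finite index. Let $W_0$ be the intersection of
the preimages of these subgroups. (If no label is finite, there is nothing to
prove.)

Let $\{s,t\}$ be the type of the first polygon. Then $rr'$ is conjugate to
$(st)^i$ for some $0<i<m$. Put $j=\gcd(i,m)$. If $j=1$, then $rr'$ has order
$m$. Finite subgroups of $W$ inject in $W/W_0$, so $r_1r_1'$ also has order $m$.
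Hence $m$ divides $m_1$.

If $j\ge2$, then $rr'$ is trivial in $W(s,t,j)$. The image of $r_1r_1'$ in that
group has finite order and lies in a torsion-free subgroup, so it is trivial
too. But the dihedral group of a polygon of any type other than $\{s,t\}$
injects in $W(s,t,j)$. Therefore the second polygon has type $\{s,t\}$, and
$m_1=m$.
\end{proof}

\begin{propn}\label{prop:color}
For each pattern $(\cL,\cD)$ there is an admissible pair $(\cL^*,\cD^*)$, with
$\cL\subseteq\cL^*$ and $\cD\subseteq\cD^*$, that has only finitely many
$W$-translates.
\end{propn}

\begin{proof}
Let $\cO$ be the ring of integers of a number field containing all the
$\kappa_{st}$. The $W$-invariant module $\Lambda=\bigoplus_s\cO\alpha_s$ contains
all roots, and the form is $\cO$-valued on it. Let $C\subset\cO$ consist of the
values of the form on pairs of roots of the pattern, together with its values
on pairs of roots of crossing walls. This set is finite.

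Whenever $\alpha,\beta,\gamma$ are roots of walls crossing one polygon and
$\alpha\ne\pm\beta$, we have $\gamma=x\alpha+y\beta$ with $x,y$ in the number
field. Only finitely many such coefficients occur. Let $d$ be a positive integer
that multiplies all of them into $\cO$. Choose a prime $q$ not dividing $d$ such
that the elements of $C$ are distinct modulo $q\cO$. Congruences between roots
are taken modulo $q\Lambda$.

Let $\cL^*$ consist of the walls having a root congruent to a root of a wall of
$\cL$. Let $\cD^*$ consist of the walls $L'$ for which there is $L\in\cD$ such
that a root of $L'$ is congruent to a root of $L$, and the reflections in $L'$
and $L$ agree modulo $W_0$. Both sets are preserved by the finite-index subgroup
of $W_0$ acting trivially on $\Lambda/q\Lambda$. It remains to check that the
pair is admissible.

Suppose that $\cL^*$ and $\cD^*$ meet. Then a root $\alpha$ of $\cL$ is congruent
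to a root $\beta$ of $\cD$. There is a root $\gamma$ of $\cL$ with
$|(\beta,\gamma)|<2$. The choice of $q$ gives $(\alpha,\gamma)=(\beta,\gamma)$,
contrary to (A1).

Suppose that two walls of $\cL^*$ cross. Their roots $\alpha',\beta'$ are
congruent to roots $\alpha,\beta$ of $\cL$. Then
$(\alpha,\beta)=(\alpha',\beta')$ lies in $(-2,2)$, again contrary to (A1).

Finally, suppose that two walls of $\cD^*$ cross in a $2m_1$-gon $p'$. Let
$\alpha',\beta'$ be roots of these walls, and let $\alpha,\beta$ be the congruent
roots of $\cD$ provided by the definition. As before,
$(\alpha,\beta)=(\alpha',\beta')$. So the walls of $\alpha$ and $\beta$ cross in
some $2m$-gon, and $m$ divides $m_1$ by Lemma~\ref{lem:divide}. By (A2) this
$2m$-gon is crossed by a wall of $\cL$, with root $\gamma=x\alpha+y\beta$. Put
$\gamma'=x\alpha'+y\beta'$. The linear map
$\alpha\mapsto\alpha'$, $\beta\mapsto\beta'$ is an isometry of planes, so the
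angle between $\gamma'$ and $\alpha'$ is a multiple of $\pi/m$, and hence of
$\pi/m_1$. By (W2), $\gamma'$ is a root of a wall crossing $p'$. Since
$\gamma'-\gamma\in\Lambda$ and $d(\gamma'-\gamma)\in q\Lambda$, the roots
$\gamma'$ and $\gamma$ are congruent. This wall therefore belongs to $\cL^*$.
\end{proof}

\section{Free kernels}\label{sec:kernel}

A \emph{row} is a finite embedded path in a wall $H$ containing at least one
polygon. The wall is part of the data. The edges of its polygons that are dual
to $H$ are its \emph{middle edges}. A \emph{shelling} of $\Sigma$ is a partition
of the set of polygons into rows, together with a well-ordering of these rows,
such that
\begin{itemize}
\item[$(*)$] no middle edge of a row lies in a polygon of an earlier row.
\end{itemize}

\begin{propn}\label{prop:free}
Suppose that $\Sigma$ has a shelling. Let $K$ be a normal subgroup of $P$ such
that $\pi_1X(\bd^-B)\to P/K$ is injective for every row $B$ of the shelling.
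Then $K$ is free.
\end{propn}

\begin{proof}
By $(*)$, an edge is a middle edge of at most one row. Also, an edge of
$\bd^\pm B$ that is a middle edge of some row must belong to a row earlier
than $B$.

Let $X_K$ be the cover of $X$ with fundamental group $K$. Each $2$-cell of $X$
lies in exactly one of the strips $\Theta\times[0,1]$ of the rows. By
Lemma~\ref{lem:strip} and the hypothesis, $\pi_1\Theta$ injects in $P/K$. Hence
the lifts of a strip to $X_K$ have the form $T\times[0,1]$, where $T$ is a tree.
Call the edges $\{v\}\times[0,1]$ \emph{vertical}. Each lift of an arrow over a
middle edge is a vertical edge of exactly one lifted strip.

Choose a base vertex in each $T$. For any other vertex $v$, consider the $2$-cell
over the edge joining $v$ to its neighbor $v'$ nearer to the base vertex. Its
relation expresses the vertical edge at $v$ in terms of the vertical edge at
$v'$, vertical edges of earlier rows, and edges that are not vertical. Every
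$2$-cell of $X_K$ arises in this way exactly once. Ordering first by row and then
by distance to the base vertex is well-founded, so we may eliminate all these
vertical edges together with all the relations. The fundamental groupoid of
$X_K$ is therefore free on the remaining edges, and $K$ is free.
\end{proof}

\begin{propn}\label{prop:criterion}
Suppose that $\Sigma$ has a shelling, and that there are finitely many patterns
whose $W$-translates detect all of its rows. Then the conclusions of Theorem~A
hold for $A$.
\end{propn}

\begin{proof}
Enlarge each pattern as in Proposition~\ref{prop:color}, and take all translates.
This gives finitely many admissible pairs which together detect all rows. Let
$\psi_i\colon P\to G_i$, for $1\le i\le N$, be the homomorphisms given by
Proposition~\ref{prop:action}, and let $K$ be the intersection of their kernels.
Then $P/K$ embeds in $G_1\times\dots\times G_N$, and $K$ is free by
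Proposition~\ref{prop:free}. So $P$ is poly-free, and
Proposition~\ref{prop:virtual} applies.
\end{proof}

A row consisting of one polygon is always easy to detect. Take its wall as the
only living wall, and the other walls crossing the polygon as the dead ones.
This is a pattern by (W2), and there are finitely many such patterns up to
translation.

\section{Every Artin group of large type is virtually poly-free}\label{sec:large}

In this section all labels are at least $3$, so $\kappa_{st}\ge1$ for all
$s\neq t$. The \emph{height} $h(\alpha)$ of a root is the sum of its coordinates.
The height of a wall is the height of its positive root.

Only finitely many walls have height below a given bound. Indeed, by (W2) the
positive values of the form on pairs of roots are bounded below by some
$\varepsilon>0$. If $\alpha$ is a positive root that is not simple, then
$(\alpha,\alpha_s)>0$ for some $s$, and $s\alpha$ is a positive root of height at
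most $h(\alpha)-\varepsilon$. So $\alpha$ is carried to a simple root by a word
of length at most $h(\alpha)/\varepsilon$.

List the walls in order of nondecreasing height, and \emph{assign} each polygon
to the last wall that crosses it. The polygons assigned to a wall $H$ form a
subforest of $H$. It is finite, by (W2) and the preceding paragraph.

\begin{lem}\label{lem:rows}
Each component of this forest is a row. If a component has two polygons, then
their types are $\{s,t\}$ and $\{s,u\}$ with $m_{tu}<\infty$. If it has at least
three, then they all lie in one coset of a subgroup generated by three elements
of $S$ whose three labels equal $3$.
\end{lem}

\begin{proof}
Let $p$ be a polygon of type $\{a,b\}$ assigned to $H$, and let $w$ be its
shortest vertex. The root $wa\alpha_b=w\alpha_b+\kappa_{ab}w\alpha_a$ has greater
height than both $w\alpha_a$ and $w\alpha_b$. Hence neither edge of $p$ at $w$ is
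dual to $H$. The lower endpoints of the two edges of $p$ dual to $H$ are thus
\[
c=w\,\underbrace{ab\cdots}_{k}\qquad\text{and}\qquad
c'=w\,\underbrace{ba\cdots}_{k'},\qquad k,k'\ge1,\quad k+k'=m_{ab}-1.
\]
It follows that if $\{c,cs\}$ is dual to $H$, with $c$ on the lower side, and a
polygon of type $\{s,t\}$ containing this edge is assigned to $H$, then $t$ is a
descent of $c$. By (W3), there are at most two such polygons at each edge dual to
$H$, and if their types are $\{s,t\}$ and $\{s,u\}$ then $m_{tu}<\infty$. This
proves the first two assertions.

Now suppose that $p$ has a neighbor in the row at each end. Then $c$ and $c'$
have descents $t$ and $t'$, respectively, outside $\{a,b\}$. Write
$n_x(v)=h(v\alpha_x)$ for $x\in S$ and $v\in W$. Then $x$ is a descent of $v$
exactly when $n_x(v)<0$, and
\[
n_y(vx)=n_y(v)+\kappa_{xy}\,n_x(v)\qquad(y\ne x).
\]
In particular, $n_t$ increases along the path from $w$ to $c$. So $t$ is a
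descent of every vertex on this path, and the same holds for $t'$ and the path
from $w$ to $c'$. Applying this to $wa$ and $wb$ gives
\[
-n_t(w)>n_a(w)>0,\qquad -n_{t'}(w)>n_b(w)>0.
\]

Suppose that $t\ne t'$. By symmetry assume $n_a(w)\le n_b(w)$. Then each of
$n_a(wt')$, $n_b(wt')$ and $n_t(wt')$ is negative, which contradicts (W3). Hence
$t=t'$.

Now $w$ makes both $a\alpha_t$ and $b\alpha_t$ negative, and
\[
(a\alpha_t,b\alpha_t)=2-\kappa_{at}^2-\kappa_{bt}^2
-\kappa_{at}\kappa_{bt}\kappa_{ab}.
\]
If $m_{at}$ or $m_{bt}$ exceeded $3$, this would be at most $-1-\sqrt2$, contrary
to (W4). So $m_{at}=m_{bt}=3$. If $m_{ab}\ge4$, we may assume that $k\ge2$, and
then $w$ also makes the positive root $ab\alpha_t$ negative. Since
$(b\alpha_t,\alpha_a)=-1-\kappa_{ab}$, we get
\[
(ab\alpha_t,b\alpha_t)=2-(1+\kappa_{ab})^2\le-2,
\]
again contrary to (W4). Thus $m_{ab}=3$.

We have shown that $p$ and its two neighbors lie in $w\langle a,b,t\rangle$, where
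all three labels are $3$. Two consecutive polygons of a row lie in only one coset
of a subgroup generated by three elements of $S$. So this coset is the same for
all interior polygons of the row.
\end{proof}

\begin{lem}\label{lem:pair}
Let $s,t,u\in S$ be distinct with finite labels, and let $H$ be the wall of $s$.
The row in $H$ formed by the polygons $\langle s,t\rangle$ and
$\langle s,u\rangle$ is detected by a pattern.
\end{lem}

\begin{proof}
Let $\cD$ be the set of transverse walls of the row. Put $\delta=t\alpha_u$, and
let $\cL$ consist of $H$ and the walls of $\delta$ and $s\delta$. We have
\[
(\delta,\alpha_s)=-(s\delta,\alpha_s)=-\kappa_{su}-\kappa_{tu}\kappa_{st}\le-2,
\qquad(\delta,s\delta)=2-(\delta,\alpha_s)^2\le-2.
\]
So (A1) holds. Every wall of $\cD$ crosses $H$, so $\cD$ is disjoint from $\cL$.

We check (A2). Two dead walls crossing the same polygon of the row meet only in
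that polygon, which is crossed by $H$. To treat the other pairs, put
$\theta=\pi/m_{st}$, $\theta'=\pi/m_{su}$, $c=\cos\theta$ and $c'=\cos\theta'$.
Then $c,c'\ge\frac12$. The vectors $v=\alpha_t+c\alpha_s$ and
$v'=\alpha_u+c'\alpha_s$ are orthogonal to $\alpha_s$, and
$(v,v')=-\kappa_{tu}-2cc'$. The dead walls of the two polygons have roots
\[
\beta_i=\frac{\sin i\theta}{\sin\theta}\,v-\cos(i\theta)\,\alpha_s,\qquad
\gamma_j=\frac{\sin j\theta'}{\sin\theta'}\,v'-\cos(j\theta')\,\alpha_s,
\]
for $0<i<m_{st}$ and $0<j<m_{su}$. Therefore
\[
(\beta_i,\gamma_j)\le2\cos(i\theta)\cos(j\theta')
-\frac{\sin i\theta}{\sin\theta}\,\frac{\sin j\theta'}{\sin\theta'}\,(1+2cc').
\]
Both fractions are at least $1$. If $2\le i\le m_{st}-2$, then the first is at
least $2c$ and $|\cos i\theta|\le2c^2-1$, so
\[
(\beta_i,\gamma_j)\le2(2c^2-1)c'-2c(1+2cc')=-2c-2c'\le-2.
\]
The case $2\le j\le m_{su}-2$ is symmetric. If $(i,j)$ is $(1,m_{su}-1)$ or
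$(m_{st}-1,1)$, then $(\beta_i,\gamma_j)\le-1-4cc'\le-2$. In all these cases the
walls do not cross.

The remaining pairs of roots are $(\alpha_t,\alpha_u)$ and
$(s\alpha_t,s\alpha_u)$. Their walls cross in the polygons $\langle t,u\rangle$
and $s\langle t,u\rangle$, which are crossed by the walls of $\delta$ and
$s\delta$, respectively. So the pair is admissible. It is finite, and hence a
pattern.
\end{proof}

\begin{thmA}
Let $A$ be an Artin group of large type. Then $P$ has a free normal subgroup
$K$ such that $P/K$ embeds in a direct product of finitely many free-by-free
groups. In particular, $P$ is poly-free and $A$ is virtually poly-free.
\end{thmA}

\begin{proof}
Order the rows of Lemma~\ref{lem:rows} according to the list of walls, taking the
finitely many rows of each wall in any order. Let $e$ be a middle edge of a row
$B$ in the wall $H$. A polygon containing $e$ is crossed by $H$, so it is assigned
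either to a later wall or to $H$. In the second case it belongs to $B$. Thus
$(*)$ holds, and we have a shelling.

Rows with one polygon were treated at the end of Section~\ref{sec:kernel}. Rows
with two polygons are translates of those in Lemma~\ref{lem:pair}. Any longer row
can be translated into a subgroup $\langle a,b,t\rangle$ whose labels are all $3$.
The walls of this subgroup are the lines of the equilateral tiling of the
Euclidean plane, which fall into three parallel classes. Let $\cL$ be the class
containing the wall of the row, and let $\cD$ be the union of the other two.
The form takes the values $\pm2$ on roots from the same class, and $\pm1$ on roots
from different classes. Each vertex of the tiling lies on a line of each class.
So $(\cL,\cD)$ is a pattern, and it detects the row.

Only finitely many patterns have been used, and
Proposition~\ref{prop:criterion} completes the proof.
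\end{proof}

\section{Triangle groups of type $(2,3,m)$}\label{sec:triangle}

Let $W$ be the triangle group of type $(2,3,m)$ with $m\ge10$. We use the tiling
of the hyperbolic plane dual to $\Sigma$. It is the barycentric subdivision of the
regular triangulation $\mathcal T$ with $m$ triangles at each vertex. The walls
are the lines extending the edges and the medians of the triangles. The
$2m$-gons, hexagons and squares of $\Sigma$ correspond respectively to the
vertices of $\mathcal T$, the centers of its triangles, and the midpoints of its
edges. We refer to all of these as \emph{points}.

A row is now a sequence of consecutive points on a wall. Call the two points
immediately before and after it on the wall its \emph{ends}. Condition $(*)$ says
precisely that the ends of each row belong to later rows.

\begin{lem}\label{lem:tdt}
Let $uv$ be an edge of $\mathcal T$, with midpoint $d$, and let $t,t'$ be the
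centers of the adjacent triangles. There is a pattern that detects the rows
$(t,d,t')$ and $(t,d)$.
\end{lem}

\begin{proof}
The wall $H$ of these rows is the perpendicular bisector of $uv$. Let $\cD$
consist of the five transverse walls, namely the lines $uv$, $ut$, $ut'$, $vt$
and $vt'$. The lines $ut$ and $vt'$ make equal alternate angles with $uv$, so they
do not meet. The same holds for $ut'$ and $vt$. Hence dead walls cross only at
$t$, $t'$, $u$ and $v$.

Let $M$ be a wall through $v$ making the angle $3\pi/m$ with $uv$. The right
triangle $vdt$ gives $\cosh|vd|=1/(2\sin(\pi/m))$. A line through $v$ making an
acute angle $\phi$ with $uv$ meets $H$ if and only if $\sin\phi\,\cosh|vd|<1$.
Since
\[
\sin(3\pi/m)\cosh|vd|=\tfrac32-2\sin^2(\pi/m)>1,
\]
the wall $M$ misses $H$. Its mirror image $M'$ in $H$ passes through $u$ and lies
on the other side of $H$. Take $\cL=\{H,M,M'\}$.
\end{proof}

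\begin{thmB}
The conclusions of Theorem~A hold for the triangle Artin group of type
$(2,3,m)$ whenever $m\ge10$.
\end{thmB}

\begin{proof}
By Proposition~\ref{prop:criterion}, it suffices to construct a shelling whose
rows are single points or are of the two kinds in Lemma~\ref{lem:tdt}.

Fix a vertex $o$ of $\mathcal T$. The vertices at combinatorial distance $n\ge1$
from $o$ form a cycle, the $n$th \emph{layer}, which we orient counterclockwise.
Write $u^+$ for the successor of $u$ in its layer. Each $u\neq o$ has one or two
neighbors in the preceding layer, its \emph{parents}. Accordingly it has $k=m-3$
or $k=m-4$ neighbors $u_1,\dots,u_k$ in the next layer, listed counterclockwise.
The vertex $u_k$ is also the first such neighbor of $u^+$, and each of
$u_2,\dots,u_{k-1}$ has $u$ as its only parent. In particular, two consecutive
vertices of a layer never both have two parents.

Associate the following points with $u$. Let $d_0$ be the midpoint of $uu^+$, and
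let $d_j$ be the midpoint of $uu_j$. For $j<k$, let $t_j$ be the center of
$uu_ju_{j+1}$, and let $t_k$ be the center of $uu_ku^+$. Every midpoint or center
that is not adjacent to $o$ is associated with exactly one $u$. Divide $u$ and its
associated points into rows as follows.
\begin{center}
\begin{tabular}{c|l|l}
kind & row & ends\\
\hline
I & $(d_0)$ & $u$, $u^+$\\
I & $(d_1)$ & $u$, $u_1$\\
II & $(t_k,d_k)$ & $u^+$, $t_{k-1}$\\
III & $(u)$ & $t_1$, and the point $z$ opposite $t_1$ at $u$\\
IV & $(t_j,d_{j+1})$, \ $1\le j\le k-3$ & $u_j$, $t_{j+1}$\\
IV & $(t_{k-2},d_{k-1},t_{k-1})$ & $u_{k-2}$, $u_k$
\end{tabular}
\end{center}
Among the $2m$ points adjacent to $u$, the points $t_1,d_2,t_2,\dots,d_k,t_k$
occur consecutively, and $z$ comes $m$ steps after $t_1$. If $u$ has one parent,
then $t_{k-1}$ comes $2k-4=2m-10\ge m$ steps after $t_1$. So $z$ lies in a row of
$u$ of kind IV. If $u$ has two parents, then $t_k$ comes $2k-2=2m-10\ge m$ steps
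after $t_1$. So $z$ lies in a row of $u$ of kind II or IV.

Treat the layers in increasing order. Within a layer, take the rows in the
following order:
\begin{enumerate}
\item all rows of kind I;
\item the rows of kind II for which $u^+$ has two parents;
\item the rows of kind III for which $u$ has two parents;
\item the remaining rows of kind II;
\item the remaining rows of kind III;
\item the rows of kind IV, in the order displayed for each $u$.
\end{enumerate}
If $u$ has two parents, then $u^+$ does not, so the row of $u$ of kind II comes at
step (4). With this observation, the table shows that the ends of every row
belong to later rows.

It remains to place $o$ and its adjacent points, which come before the first
layer. Let $o_1,\dots,o_m$ be the neighbors of $o$, indexed modulo $m$. Let $d_j$
be the midpoint of $oo_j$, and let $t_j$ be the center of $oo_jo_{j+1}$. Begin
with the row $(o)$, in any wall through $o$. Next take $(d_1)$, with ends $t_m$
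and $t_1$. Then take $(t_j,d_{j+1})$ for $j=1,\dots,m-2$, with ends $o_j$ and
$t_{j+1}$. Finally take $(t_{m-1},d_m,t_m)$, with ends $o_{m-1}$ and $o_1$. Again
all ends belong to later rows, so this is a shelling.
\end{proof}

We finish by working out the action of Proposition~\ref{prop:action} for a single
hexagon. Let $S=\{s,t\}$ with $m_{st}=3$. Declare the walls $x,y$ of $s,t$ dead,
and the wall $H$ of $sts$ living. The lower path is $s,1,t$ and the upper path is
$st,sts,ts$. The arrows $1\to s$ and $ts\to sts$ have label $x$, the arrows
$1\to t$ and $st\to sts$ have label $y$, and their reverses have label $1$. The
paths in the proof of Lemma~\ref{lem:strip}, for the upward strip, have the
following labels.
\begin{center}
\begin{tabular}{c|ccc}
 & $i=0$ & $i=1$ & $i=2$\\
\hline
$\lambda(\gamma_i^-)$ & $y$ & $x^{-1}y$ & $x^{-1}$\\
$\lambda(\gamma_i^+)$ & $y$ & $yx^{-1}$ & $x^{-1}$
\end{tabular}
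\end{center}
Comparing the loops $\gamma_{i-1}\gamma_i^{-1}$ gives $\varphi(x)=yxy^{-1}$ and
$\varphi(x^{-1}yx)=y$. Thus $\varphi(g)=(yx)\,g\,(yx)^{-1}$ for all
$g\in F(x,y)$. For the downward strip, both sides give the labels $y,1,x^{-1}$, so
its automorphism is the identity. For a row with several hexagons, each hexagon
contributes a free factor of rank two, and these factors are conjugated by
different elements. The resulting automorphism is in general not inner.

\end{document}
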